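\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,cite}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathbf W}
\newcommand{\X}{\mathbf X}
\newcommand{\nP}{\mathbf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\sM}{\mathsf M}
\newcommand{\sT}{\mathsf T}

\begin{document}

\title[Rough capillary water waves with constant vorticity]{Capillary water waves with constant vorticity and square integrable curvature}
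\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider two-dimensional gravity-capillary water waves of infinite depth with constant vorticity on the real line. We prove local well-posedness for large data in $\cH^s$ when $s>\frac12-\frac1{200}$. Earlier results required $s>\frac54$, or $s>1$ for zero vorticity. The new range contains $s=\frac12$, where the curvature is only square integrable and the velocity may be unbounded. The proof combines a normal form for the linearized equations in the arclength variable with local smoothing, Strichartz and maximal function estimates.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study a two-dimensional ideal fluid which has constant vorticity and moves under gravity and surface tension. At time $t$ it fills the region below an asymptotically flat curve $\Gamma_t$. Its velocity and pressure satisfy
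\[
\mathbf u_t+(\mathbf u\cdot\nabla)\mathbf u=-\nabla p-g\mathbf e_2,\qquad \operatorname{div}\mathbf u=0,\qquad \partial_2\mathbf u_1-\partial_1\mathbf u_2=\gamma,
\]
with $g\ge0$ and $\gamma\in\R$. The curve moves with the fluid, and on it $p=-\sigma\kappa$, where $\kappa$ is the curvature and $\sigma>0$. After rescaling time we take $\sigma=1$. Write $\mathbf u=(\gamma x_2,0)+\nabla\phi$, and let $\phi^*$ be the harmonic conjugate of $\phi$. Up to a function of time, the momentum equation becomes Bernoulli's law
\begin{equation}\label{Bernoulli}
\phi_t+\tfrac12|\mathbf u|^2+p+gx_2=\gamma\big(\phi^*+\tfrac\gamma2x_2^2\big).
\end{equation}

\subsection{The system in holomorphic coordinates}
Let $H$ be the Hilbert transform, so that $H\partial=|D|$, and let $\nP=\frac12(1-iH)$. A function on $\R$ is called holomorphic if $\nP f=f$. Let $Z=\alpha+W(t,\alpha)$ be the conformal parametrization of the fluid by the lower half plane, and set
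\[
Q=(\phi+i\phi^*)\circ Z,\qquad \W=W_\alpha,\qquad R=\frac{Q_\alpha}{1+\W},\qquad J=|1+\W|^2.
\]
The holomorphic functions $W,Q$ solve the system \cite{HIT,ITcap,ITvort,Wan}
\begin{equation}\label{WW}
\left\{\begin{aligned}
&W_t+(1+\W)\underline F+i\tfrac\gamma2W=0,\\
&Q_t-igW+\underline FQ_\alpha+i\gamma Q+\nP\Big[\frac{|Q_\alpha|^2}{J}\Big]-i\tfrac\gamma2T_1-2\nP\Im\Big[\frac{\W_\alpha}{J^{1/2}(1+\W)}\Big]=0,
\end{aligned}\right.
\end{equation}
where
\[
\underline F=\nP\Big[\frac{Q_\alpha-\bar Q_\alpha}{J}-i\frac\gamma2\Big(\frac{W}{1+\bar\W}+\frac{\bar W}{1+\W}\Big)\Big],\qquad T_1=\nP[W\bar R-\bar WR].
\]
We differentiate the second equation once and regard \eqref{WW} as a system for $\X=(W,Q_\alpha)$.

The regularity of $(\W,R)$ is usually measured in $\cH^s=H^{s+\frac12}\times H^s$. When $\gamma\ne0$ the equations for $(\W,R)$ contain $W$ itself, so we also take $W\in L^2$. This amounts to
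\[
\X\in\cX^s:=H^{s+\frac32}(\R)\times H^s(\R).
\]
Let $\cO^s$ be the open set of holomorphic pairs in $\cX^s$ for which $1+\W$ has no zero in the closed lower half plane, and put
\[
\cA_s(\X)=\|\X\|_{\cX^s}+\|(1+\W)^{-1}\|_{L^\infty}.
\]
We call $\X$ \emph{smooth} if it belongs to $\cO^s$ for all $s$. The scaling of the pure capillary problem corresponds to $s=0$.

\subsection{Previous results}
For $\gamma=0$, Alazard-Burq-Zuily \cite{ABZ} proved local well-posedness at the regularity $s>\frac32$. Dispersive estimates were found by Christianson-Hur-Staffilani \cite{CHS} and Alazard-Burq-Zuily \cite{ABZ,ABZs}. With Strichartz estimates, de Poyferr\'e-Nguyen \cite{PN} reached $s>\frac{27}{20}$ and Nguyen \cite{Nguyen} reached $s>\frac54$; see Ai \cite{Ai} for general dimensions. Wan \cite{Wan2} adapted the balanced cubic energy estimates of Ai-Ifrim-Tataru \cite{AIT} and obtained $s>1$, on the line and on the circle, for data that are small in a H\"older norm. This is the lowest threshold known to us.

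For $\gamma\neq0$, Wan \cite{Wan} proved local well-posedness on the line for $s>\frac54$. That is the theorem we improve. At the scaling regularity, special self-similar solutions with $\gamma=0$ have recently been constructed in \cite{CCGGP}. For scalar models with the same order of dispersion we refer to Molinet-Pilod-Vento \cite{MPV}.

\subsection{The main results}
Throughout the article,
\[
\epsilon=\frac1{200},\qquad s_*=\frac12-\epsilon.
\]
We begin with an a priori estimate, which needs no pointwise control of the velocity or the curvature.

\begin{theorem}\label{t:Energy}
Let $s>s_*$ and $M_0\geq1$. There are $T,C>0$ and $s_1>s$, depending only on $s,M_0,g,\gamma$, with the following property. If $\X_0$ is smooth and $\cA_s(\X_0)\le M_0$, then the smooth solution of \eqref{WW} with data $\X_0$ exists on $[0,T]$, and
\[
\sup_{0\le t\le T}\cA_{s'}(\X(t))\le C\cA_{s'}(\X_0),\qquad s\le s'\le s_1.
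\]
\end{theorem}

It comes with a Strichartz estimate, whose gain slightly exceeds the $\frac14$ derivative of \cite{ABZs,Nguyen,Wan}. Here $C_*^a$ is the Zygmund space.

\begin{theorem}\label{t:Str}
For $\mu<\frac14+\epsilon$, the solutions in Theorem \ref{t:Energy} satisfy
\[
\|(\W,R)\|_{L^4([0,T];C_*^{s+\mu}\times C_*^{s-1/2+\mu})}\le C(s,\mu,M_0,g,\gamma).
\]
\end{theorem}

Our main theorem follows from these bounds and a bound for the linearized flow.

\begin{theorem}\label{t:Main}
Let $g\ge0$, $\gamma\in\R$ and $s>\frac12-\frac1{200}$. Then \eqref{WW} is locally well-posed in $\cO^s$. More precisely, each point of $\cO^s$ has a neighborhood $\mathcal U$ and a time $T>0$, the latter depending only on $s,g,\gamma$ and on $\cA_s$ at that point, such that:
\begin{enumerate}
\item Existence: each $\X_0\in\mathcal U$ is the initial value of a solution $\X\in C([0,T];\cO^s)$.
\item Continuous dependence: the map $\X_0\mapsto\X$ is continuous from $\mathcal U$ to $C([0,T];\cX^s)$, and
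\begin{equation}\label{Lip}
\|\X-\X'\|_{L^\infty_t\cX^{s-3/2}}\lesssim\|\X_0-\X_0'\|_{\cX^{s-3/2}},\qquad \X_0,\X_0'\in\mathcal U.
\end{equation}
\item Uniqueness: $\X$ is the limit of every sequence of smooth solutions whose data converge to $\X_0$ in $\cX^s$.
\end{enumerate}
\end{theorem}

Uniqueness has the same meaning as in \cite{Wan,Wan2} for $s\le\frac32$. For $\gamma=0$ the condition $W\in L^2$ can be dropped, as explained at the end of Section \ref{s:Cauchy}.

The exponent $s=\frac12$ is a natural one. It says that the curvature is in $L^2$ and the velocity on the surface is in $H^{1/2}$. It is also the last exponent at which the frequency shift $i(\bar\nP[\bar RR_\alpha]-\nP[R\bar R_\alpha])$, a coefficient of the system for $(\W,R)$, is integrable. Indeed, this function is nonnegative and its integral is a multiple of $\|R\|_{\dot H^{1/2}}^2$. The number $\frac1{200}$ serves to include this exponent and is not optimal. We do not reach the full subcritical range, and the case $0<s\le s_*$ remains open. Our threshold is the number of derivatives lost in a maximal function estimate, and that loss is $\frac38$ even for constant coefficients.

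The proof has three parts.

First, we work with the linearized equations in the arclength variable, where the leading coefficient is constant. They govern differences of solutions and also the time derivative of a solution, so one linear estimate serves both purposes. For the arclength formulation see \cite{AM,CHS}, and for the linearized unknowns see \cite{BHL,HIT}.

Second, a paradifferential normal form in the spirit of \cite{AIT,Wan2} removes all quadratic terms except transport. The cubic terms are then estimated by pairing local smoothing with a maximal function estimate, as in Kenig-Ponce-Vega \cite{KPV}.

Third, we prove these dispersive estimates. Transversal bilinear bounds come from interaction identities, following Planchon-Vega \cite{PV} and Ifrim-Tataru \cite{ITqnls}; see Ifrim-Pineau-Tataru \cite{IPT} for their use on three-dimensional gravity waves. Most of the transport is removed by a phase of order $\frac12$. Gauges of this kind appear in Alazard-Baldi \cite{AB}, Herr-Ionescu-Kenig-Koch \cite{HIKK} and Ai-Liu \cite{AL}. What remains is the transport caused by oscillations of the length of the surface. We show that it has a null structure, and we absorb it by subdividing \emph{space}, much as Tataru \cite{Tataru} and Ai \cite{Ai} subdivide time. The null structure is what takes us past $s=\frac12$.

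Section \ref{s:Bounds} contains the function spaces and the bounds for the coefficients. The linearized system is reduced in Section \ref{s:Reduction}, and the dispersive estimates are proved in Section \ref{s:Disp}. The three theorems are proved in Section \ref{s:Cauchy}.

\section{Bilinear estimates and water waves related bounds}\label{s:Bounds}

\subsection{Norms and function spaces}
Functions are defined on $[0,T]\times\R$ with $T\le1$, and $\|\cdot\|_2$ is the space-time $L^2$ norm. The Fourier variable is $k$, and $\lambda,\mu,\nu\in\{1,2,4,\dots\}$. We write $f_\lambda=P_\lambda f$ for the Littlewood-Paley pieces. Their spectrum lies in $|k|\le2$ if $\lambda=1$, and in $\lambda/2\le|k|\le2\lambda$ otherwise. Convolution with $\lambda\langle\lambda x\rangle^{-10}$ is denoted by $\sM_\lambda$. Define
\begin{align*}
\|f\|_{S_\lambda}={}&\|f\|_{L^\infty_tL^2_x}+\lambda^{\frac14}\|f\|_{L^\infty_xL^2_t}+\lambda^{\frac14-s_*}\|f\|_{L^4_tL^\infty_x}+\lambda^{-s_*}\|f\|_{L^2_xL^\infty_t}\\
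&+\lambda^{-\frac14}\Big(\sum_{j\in\mathbb Z}\|f\|^2_{L^\infty_tL^2_x([j,j+1])}\Big)^{\frac12},\\
\|f\|_{N_\lambda}={}&\inf_{f=f'+f''+f'''}\Big(\|f'\|_2+\lambda^{-\frac14}\|f''\|_{L^1_xL^2_t}+\lambda^{s_*-\frac14}\|f'''\|_{L^2_tL^1_x}\Big).
\end{align*}
Solutions, quadratic terms and perturbative terms are measured, respectively, by
\[
\|f\|_{S^a}^2=\sum_\lambda\lambda^{2a}\|f_\lambda\|_{S_\lambda}^2,\qquad
\|f\|_{Y^a}=\sup_\lambda\lambda^a\|f_\lambda\|_2,\qquad
\|f\|_{N^a}=\sup_\lambda\lambda^a\|f_\lambda\|_{N_\lambda}.
\]
The inequalities of H\"older and Bernstein give
\begin{equation}\label{dual}
\|fF\|_{L^1_{t,x}}\le\|f\|_{S_\lambda}\|F\|_{N_\lambda},\qquad Y^a\subset N^a\subset Y^{a-\frac34}.
\end{equation}
They also give, with an absolute constant $C$,
\begin{equation}\label{short}
\|f_\lambda\|_{S_\lambda}\le C\|f_\lambda\|_{L^2_xL^\infty_t}\le C\big(\|f_\lambda(0)\|_{L^2}+T^{\frac12}\|\partial_tf_\lambda\|_2\big)\qquad\text{if }T\le\lambda^{-2}.
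\end{equation}

We fix parameters
\[
0<\eta<\epsilon/2,\qquad \delta=\eta/8,\qquad r_0=s_*+\eta,\qquad r\ge r_0 .
\]
A statement such as $f\in S^a$ or $f=f'+Y^a$ always includes the corresponding norm bound. In a product we use the regularity $r$ for a factor of highest frequency and $r_0$ for the others. For $f\in S^r$ we have
\begin{equation}\label{basic}
\|f_\lambda\|_{L^2_xL^\infty_t}\lesssim\lambda^{-\eta},\qquad \|f_\lambda\|_{L^4_tL^\infty_x}\lesssim\lambda^{-\frac14-\eta},\qquad\|f_{\le\lambda}\|_{L^\infty_{t,x}}\lesssim\lambda^\epsilon .
\end{equation}

\subsection{Bilinear estimates}
Let $c$ be a small absolute dyadic constant, chosen in Lemma \ref{l:Morawetz}. We use the paraproducts
\[
T_f\psi=\sum_{c\lambda\ge1}f_{\le c\lambda}\psi_\lambda,\qquad \Pi(f,\psi)=f\psi-T_f\psi-T_\psi f,\qquad C(f,\psi)=f\psi-T_f\psi .
\]
Since $T_f$ preserves the sign of the frequency, it commutes with $H$.

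\begin{lemma}
Suppose that $\|f_\mu\|_{S_\mu}\le1$ and $\|\psi_\nu\|_{S_\nu}\le1$. Then
\begin{align}
\|f_\mu\psi_\nu\|_2&\le\mu^{s_*}\nu^{-\frac14},\label{P1}\\
\|f_\mu F\|_{N_\lambda}&\le\min(\mu,\lambda)^{s_*}\lambda^{-\frac14}\|F\|_2,\label{P2}\\
\|P_\lambda(f_\mu\psi_\nu)\|_{S_\lambda}&\lesssim\min(\mu,\nu)^{\frac12}.\label{P3}
\end{align}
If $\mu\sim\nu\gtrsim\lambda$, the left side of \eqref{P3} is also $O(\lambda^{1-s_*}\nu^{1/4})$.
\end{lemma}

\begin{proof}
For \eqref{P1} use $L^2_xL^\infty_t\cdot L^\infty_xL^2_t\subset L^2$. For \eqref{P2} use $L^2_xL^\infty_t\cdot L^2\subset L^1_xL^2_t$ or $L^\infty_tL^2_x\cdot L^2\subset L^2_tL^1_x$. If $\mu\ll\nu$, then \eqref{P3} follows from $\|f_\mu\|_{L^\infty}\lesssim\mu^{1/2}$. If $\mu\sim\nu$, the Cauchy-Schwarz inequality gives $|P_\lambda(f_\mu\psi_\nu)|\lesssim\lambda^{1/2}(\sM_\lambda|\psi_\nu|^2)^{1/2}$. All Lebesgue exponents in $S_\lambda$ are at least $2$, so each of the five unweighted norms of the product is at most $C\lambda^{1/2}$ times that of $\psi_\nu$. This proves \eqref{P3}. It also proves the last claim, except for the $L^2_xL^\infty_t$ norm. For that norm, bound the kernel of $\sM_\lambda$ by $\lambda\langle x\rangle^{-10}$ and use the fifth norm of $\psi_\nu$.
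\end{proof}

Summing these bounds, we obtain for $f\in S^{r-i}$ and $\psi\in S^{r-j}$ that
\begin{equation}\label{para}
\begin{gathered}
T_f\psi\in Y^{r-j+\frac14}\ \ (i\le0),\qquad T_f\psi\in Y^{r-i-j+\frac14+\eta}\ \ (i\ge\tfrac12),\\
\Pi(f,\psi)\in Y^{r-i-j+\frac14+\eta}\ \ (i+j\le\tfrac12),
\end{gathered}
\end{equation}
and also
\begin{equation}\label{prod}
S^r\cdot S^r\subset S^{r-\epsilon}\cap Y^{r+\frac14},\qquad S^r\cdot S^{r-\frac12}\subset S^{r-1}\cap Y^{r-\frac14}.
\end{equation}

A \emph{block} is a triple $(\lambda,\nu,\mu)$ whose two largest entries are comparable. A bilinear expression has \emph{size} $\mathfrak m=\mathfrak m(\lambda,\nu,\mu)$ if it is a sum over blocks of terms $\mathfrak m\,P_\lambda B^{\lambda\nu\mu}(f_\nu,\psi_\mu)$ of the following kind. With input frequencies $k_1,k_2$ and $k=k_1+k_2$, the symbol of $B^{\lambda\nu\mu}$ is a function of $(k/\lambda,k_1/\nu,k_2/\mu)$ lying in a bounded subset of $C_c^\infty(\R^3)$. By Fourier inversion, $P_\lambda B^{\lambda\nu\mu}(f_\nu,\psi_\mu)$ is an integral of
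\begin{equation}\label{sep}
P'_\lambda(P'_\nu f\cdot P'_\mu\psi)
\end{equation}
against a rapidly decreasing function of $y\in\R^3$, where the primes denote composition with translations by $y_0/\lambda$, $y_1/\nu$, $y_2/\mu$. Thus all product estimates apply to such terms.

\begin{lemma}\label{l:cubic}
Fix $\lambda$. Let $f\in S^r$, and let $F^\nu$ be functions with $\|F^\nu\|_2\lesssim\nu^{3/4-r}$. The sum of $\|F^\nu f_\mu\|_{N_\lambda}$ over blocks is $O(\lambda^{1/2-r-\delta})$ in each of the following cases:
\begin{enumerate}
\item $\|F^\nu\|_2\lesssim\lambda^{3/4-r-\delta}$ for $\nu\sim\lambda$;
\item the sum is restricted to $\mu\gtrsim\lambda^{1/8}$.
\end{enumerate}
In particular, an expression of size $1$ maps $Y^{r-\frac34+\eta}\times S^r$ into $N^{r-\frac12+\delta}$.
\end{lemma}

\begin{proof}
By \eqref{P2}, a block with $\nu\ll\mu\sim\lambda$ contributes $\nu^{3/4-r_0}\lambda^{s_*-1/4-r}$, and one with $\nu\sim\mu\gg\lambda$ contributes $\lambda^{s_*-1/4}\nu^{3/4-r-r_0}$. Both sum to $O(\lambda^{1/2-r-\eta})$. A block with $\nu\sim\lambda\gtrsim\mu$ contributes $\mu^{-\eta}\lambda^{-1/4}\|F^\nu\|_2$, and either hypothesis supplies the factor $\lambda^{-\delta}$.
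\end{proof}

\subsection{The equations in the arclength variable}
Let $\X$ be a smooth solution. Define $h(t,\cdot)$ by $h_x=J^{-1/2}\circ h$, so that $z=Z\circ h$ parametrizes $\Gamma_t$ by arclength. We normalize $h$ by requiring that $h(0,0)=0$ and that $z(t,0)$ moves in the normal direction. Put
\[
\ell=\log h_x,\qquad\theta=\Im\log(1+\W)\circ h,\qquad\kappa=\theta_x,\qquad\tau=z_x=e^{i\theta},\qquad n=i\tau .
\]
The velocity on the surface is $V=\bar R\circ h+\gamma\Im z=v_\tau\tau+v_nn$. We have $V=z_t+uz_x$ for a real function $u$, the \emph{advection velocity}, and the material derivative is $D_t=\partial_t+u\partial_x$. The computations below are valid even if $\Gamma_t$ intersects itself.

Differentiating $D_tz=V$ in $x$ gives
\begin{equation}\label{kin}
u=v_\tau-\int_0^x\kappa v_n\,dx',\qquad\Theta:=D_t\theta=\partial_xv_n+\kappa v_\tau .
\end{equation}
The tangential part of Euler's equation is $D_tv_\tau=\kappa_x-g\sin\theta+v_n\Theta$, that is,
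\begin{equation}\label{vt}
\partial_tv_\tau=\kappa_x+\partial_x\big(\tfrac12|V|^2-uv_\tau\big)-g\sin\theta .
\end{equation}
Define $\cK$ by $\cK(h_x\,F\circ h)=h_x\,(HF)\circ h$, so that $\cK^2=-1$. If $F$ is holomorphic, then $f=h_x\,F\circ h$ satisfies $\Im f=-\cK\Re f$. Taking $F=\W_\alpha/(1+\W)$, $F=Q_\alpha$ and $F=(1+\W)R_\alpha$, we get
\begin{gather}
\ell_x=-\cK\kappa,\label{ell}\\
-h_x\,\Im Q_\alpha\circ h=v_n+\gamma\Im z\sin\theta=\cK(v_\tau-\gamma\Im z\cos\theta),\label{vn}\\
\Theta+\gamma\sin^2\theta=e^\ell\cK\big[e^{-\ell}(u_x-\gamma\sin\theta\cos\theta)\big].\label{Theta}
\end{gather}

Next consider a family of smooth solutions, and let a dot denote the derivative in the parameter. The normal displacement of the surface and the tangential derivative of $\dot\phi$ are
\begin{equation}\label{linvar}
\xi=\Big(J^{\frac12}\Im\frac{\dot W}{1+\W}\Big)\circ h,\qquad\zeta=h_x\,\Re\big(\dot Q_\alpha-(R\dot W)_\alpha\big)\circ h .
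\end{equation}

\begin{lemma}
The pair $(\xi,\zeta)$ solves
\begin{equation}\label{lin}
\xi_t+(u\xi)_x=\cK\zeta,\qquad\zeta_t+(u\zeta)_x=(\xi_{xx}-A\xi)_x-\gamma\cK\zeta,
\end{equation}
where
\begin{equation}\label{Adef}
\begin{aligned}
A&=\cK\zeta^0+v_\tau\Theta-v_nu_x+g\cos\theta-\kappa^2,\\
\zeta^0&=\kappa_x-\tfrac12\partial_x|V|^2-g\sin\theta-\gamma v_n.
\end{aligned}
\end{equation}
Moreover, $(v_n,\zeta^0)$ is itself a solution of \eqref{lin}.
\end{lemma}

\begin{proof}
Let $\dot z$ be the variation of the surface at a fixed Lagrangian label. Then $\xi=\dot z\cdot n$ and $D_t\dot z=\nabla\dot\phi+(\dot z\cdot\nabla)\mathbf u$. We have $D_tn=-\Theta\tau$, $n\cdot\partial_\tau\mathbf u=\Theta$ and, by incompressibility, $n\cdot\partial_n\mathbf u=-u_x$. Hence $D_t\xi=\partial_n\dot\phi-u_x\xi$. Since $\partial_n\dot\phi=-\partial_\tau\dot\phi^*=\cK\zeta$, this is the first equation.

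By \eqref{Bernoulli}, $D_t\dot\phi=-\dot p+\gamma\dot\phi^*$ up to a function of time. Varying $p=-\kappa$ gives $\dot p+\xi\partial_np=-\xi_{xx}-\kappa^2\xi$. Applying $\partial_x$, we obtain the second equation with $A=-\partial_np-\kappa^2$.

For the family of time translates, $\xi=v_n$ and $\dot\phi=\phi_t$, and \eqref{Bernoulli} gives $\zeta=\zeta^0$. Finally, the normal part of Euler's equation is $-\partial_np=\partial_n\phi_t+v_\tau\Theta-v_nu_x+g\cos\theta$.
\end{proof}

\subsection{Water waves related bounds}\label{s:WWbounds}
From here through Section \ref{s:linest} we assume that $\X$ is a smooth solution on $[0,T]$ with
\begin{equation}\label{boot}
\cM_r(T):=\sup_{0\le t\le T}\cA_r(\X(t))+\|\theta\|_{S^{r+\frac12}}+\|v_\tau\|_{S^r}+\|v_n\|_{S^r}\le M .
\end{equation}
Implicit constants, and the meaning of ``large $\lambda$'', may depend on $M,r,\eta,g,\gamma$, but not on $T$.

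We use the standard product, Moser and change of variable estimates. The maps $h^{\pm1}$ are bi-Lipschitz with derivatives in $1+H^{r+1/2}$. So composition with them is bounded on $H^a$ for $0\le a\le r+\frac32$, and on $C_*^a$ for $0<a<r+1$. Functions in $H^{r+1/2}$ are multipliers on $H^a$ for $|a|\le r+\frac12$, and by interpolation on $Y^a$ for $|a|<r+\frac12$. It follows, using duality for $a<0$, that $F\mapsto h_x\,F\circ h$ and $\cK$ are isomorphisms of $H^a$ for $-r-\frac32\le a\le r+\frac12$.

Put $r^+=r+\frac14+\epsilon$ and $\beta=\frac34+\eta\le r^+$. Since $\ell=-(H(\theta\circ h^{-1}))\circ h$ and $\theta\in L^4_tC_*^{r^+}\cap L^\infty_tL^2_x$,
\[
\cB(t):=1+\|\ell(t)\|_{C_*^{r^+}}\in L^4_t .
\]
We expand $\cK$ in $\ell$ as
\[
\cK=H+\cK_1[\ell]+\cK_2,\qquad\cK_1[\ell]f=\partial_x[\partial_x^{-1}\ell,H]f .
\]
The symbol of $\cK_1$ is $i\frac{k}{k_1}(\operatorname{sgn}k-\operatorname{sgn}k_2)$. It is bounded, and vanishes unless $|k_1|=|k|+|k_2|$.

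\begin{lemma}\label{l:K}
For $j\in\{\frac12,1,\frac32\}$, the operator $\cK-H$ maps $L^\infty_tH^{r-j}$ into $Y^{r-j+\frac34+\eta}$. For $j=1$ the same holds for $[e^\ell,H]$. The remainder $\cK_2$ maps $L^\infty_tH^{r-\frac32}$ into $Y^{r+\eta}$.
\end{lemma}

\begin{proof}
All these operators send the low frequency piece $f_1$ into $L^\infty_tH^{r+1/2}$; for $\cK_1$ use Young's inequality on the Fourier side. So let $\mu\ge2$ and $\Lambda=\max(\lambda,\mu)$. In a commutator with $H$, only the frequencies $\sim\Lambda$ of the coefficient can take frequency $\mu$ to frequency $\lambda$. Thus
\[
\|P_\lambda\cK_1[\ell]f_\mu\|_{L^2_x}\lesssim\cB\lambda\Lambda^{-1-r^+}\|f_\mu\|_{L^2_x},\qquad\|P_\lambda[e^\ell,H]f_\mu\|_{L^2_x}\lesssim\cB\Lambda^{-r^+}\|f_\mu\|_{L^2_x}.
\]
We claim that
\begin{equation}\label{K2}
\begin{aligned}
\|\cK_2f_\mu\|_{L^2_x}&\lesssim\cB^2\mu^{-2\beta}\|f_\mu\|_{L^2_x},\\
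\|P_\lambda\cK_2f_\mu\|_{L^2_x}&\lesssim\cB^2\lambda^{-r^+}\mu^{-\beta}\|f_\mu\|_{L^2_x}\qquad(\lambda\gg\mu).
\end{aligned}
\end{equation}
The lemma follows by summing over $\mu$, because $\cB^2\in L^2_t$ and $r^++r_0=r+\frac34+\eta$.

To prove \eqref{K2}, write $f_\mu=\partial_x\varphi$. A change of variable in the kernel of $|D|$ gives
\[
(\cK-H)\partial_x\varphi=\frac1\pi\int G(x,y)\frac{\varphi(x)-\varphi(y)}{(x-y)^2}\,dy,\qquad G=\frac{h_x(x)h_x(y)(x-y)^2}{(h(x)-h(y))^2}-1 .
\]
Let $d_\vartheta=\ell(x+\vartheta(y-x))-\ell(x)$, and put
\[
p_0=d_1,\qquad p_1=\int_0^1d_\vartheta\,d\vartheta,\qquad p_2=\int_0^1(e^{d_\vartheta}-1-d_\vartheta)\,d\vartheta .
\]
Then $G=e^{p_0}(1+p_1+p_2)^{-2}-1$, and $1+p_1+p_2$ is bounded below. The linear part of $G$ is $G_1=p_0-2p_1=(x-y)^2\partial_x\partial_y\bar\ell$, where $\bar\ell$ is the mean of $\ell$ between $x$ and $y$. It produces $\cK_1$. So $\cK_2$ is produced by the symmetric function $G_2=G-G_1$, and $G_2+2p_2$ is a smooth function of $(p_0,p_1,p_2)$ vanishing to second order at $0$. Therefore
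\begin{gather*}
|G_2(x,y)|\lesssim\cB^2\min(1,|x-y|)^{2\beta},\qquad\|G_2(\cdot,\cdot-y)\|_{C_*^{r^+}}\lesssim\cB^2|y|^\beta,\\
|G_2(x,y+y')-G_2(x,y)|\lesssim\cB^2|y'|^\beta|x-y|^\beta\qquad(2|y'|\le|x-y|),
\end{gather*}
the second bound being Moser's estimate. That bound and $\|\varphi-\varphi(\cdot-y)\|_{L^2}\lesssim\min(|y|,\mu^{-1})\|f_\mu\|_{L^2}$ give the second line of \eqref{K2}.

The kernel $\mathsf k=G_2/(x-y)^2$ has integral zero in $y$, since it is the $y$ derivative of
\[
\frac{h_x(x)}{h(x)-h(y)}-\frac1{x-y}-\partial_x\bar\ell ,
\]
which is smooth and vanishes as $|y|\to\infty$. Thus $\cK_2f_\mu=-\frac1\pi\int\mathsf k(x,y)\varphi(y)\,dy$. Since $\frac12<\beta<1$, the other two bounds show that the integral of $|\mathsf k(x,y+y')-\mathsf k(x,y)|$ in either $x$ or $y$ is $O(\cB^2|y'|^{2\beta-1})$. The function $\varphi$ is reproduced by a convolution kernel of mean zero at scale $\mu^{-1}$. Schur's test now gives the first line of \eqref{K2}.
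\end{proof}

We introduce the para-material derivative and the good unknowns of the solution:
\[
\cD=\partial_t+T_u\partial_x,\qquad\omega=P_{>1}v_\tau-T_{v_n}\theta,\qquad u^\sharp=u-\omega,\qquad U=\omega-i|D|^{\frac12}\theta_{>1}.
\]
By \eqref{basic}, $\omega,U\in S^r$. We write $\sT(u_x,f)$ for any expression of size $1$ whose blocks satisfy $\nu\lesssim\mu\sim\lambda$. The commutator of $\cD$ with a smooth multiplier of order $j$ has the form $\langle D\rangle^j\sT(u_x,\cdot)$.

\begin{lemma}\label{l:coef}
The following bounds hold.
\begin{enumerate}
\item[(i)] The function $u-v_\tau$ is bounded, $u_x,\Theta,\theta_t\in S^{r-1}$, and $\partial_tv_n\in L^\infty_tH^{r-\frac32}$. Both $\partial_tv_\tau-\kappa_x$ and $\zeta^0-\kappa_x$ belong to $S^{r-1-\epsilon}\cap Y^{r-1}$.
\item[(ii)] $\partial_xu^\sharp\in Y^{r-\frac14+\eta}$ and $\|\partial_xu^\sharp_\nu\|_{L^2_tL^\infty_x}\lesssim\nu^{-2\eta}$.
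\item[(iii)] $(\cD+i|D|^{\frac32})U\in Y^{r-\frac34+\eta}$ and $\cD H\omega=|D|\kappa+Y^{r-\frac34+\eta}$.
\item[(iv)] Multiplication by $A-|D|\kappa$ maps $S^r$ into $N^{r-\frac12+\delta}$.
\item[(v)] Let $e=v_n-Hv_\tau$ and $\lambda\ge2$. Then $\|e_\lambda\|_{L^2_xL^\infty_t}\lesssim\lambda^{\frac18-r}$, and the last four terms of $\|e_\lambda\|_{S_\lambda}$ are $O(\lambda^{-r-\eta})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Indicators of intervals are uniformly bounded multipliers on $H^{1/4}$. So the integral in \eqref{kin} is $O(\|\kappa\|_{H^{-1/4}}\|v_n\|_{H^{1/4}})$. By \eqref{kin} and \eqref{prod}, $u_x,\Theta\in S^{r-1}$. Hence $u_{>1}\in S^r$, while $u_1$ is bounded with all its $x$ derivatives and acts as a multiplier on all our spaces. Also $\sin\theta\in S^{r+1/2}$, by Moser's estimate in each of the five Besov norms that make up this space. The other claims follow from \eqref{prod}, \eqref{vt}, \eqref{Adef}, and the identities
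\begin{equation}\label{thetat}
\theta_t=\partial_xv_n+(v_\tau-u)\kappa=\partial_xv_n+Y^{r-\frac12},\qquad\partial_tv_n=\cK\zeta^0-(uv_n)_x .
\end{equation}
From \eqref{P1} we also obtain
\begin{equation}\label{Tbound}
\sT(u_x,\cdot):S^a\to Y^{a-\frac34+\eta}.
\end{equation}

(ii) We have $\partial_xu^\sharp=\partial_xP_1v_\tau+T_{\partial_xv_n}\theta-T_\kappa v_n-\Pi(\kappa,v_n)$. For the first claim use \eqref{para}. For the second, put both factors in $L^4_tL^\infty_x$ and use \eqref{basic}.

(iii) Apply Lemma \ref{l:K} with $j=1$ to $e^{-\ell}u_x$ in \eqref{Theta}. This gives
\begin{equation}\label{ThetaH}
\Theta=Hu_x+Y^{r-\frac14+\eta}.
\end{equation}
By \eqref{para} and (ii), it follows that
\[
\cD\theta=\Theta-C(u,\kappa)=|D|\omega+Y^{r-\frac14+\eta}.
\]
Let $\equiv$ denote equality modulo $Y^{r-3/4+\eta}$. By \eqref{para}, $\partial_x(f\psi)\equiv T_f\psi_x+T_\psi f_x$ for $f,\psi\in S^r$, and also for $f=u$. For these $f$, the operator $T_f$ loses at most $\epsilon$ derivatives. So \eqref{vt} gives
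\[
\cD v_\tau\equiv\kappa_x+T_{v_n}\partial_xv_n+T_{v_\tau}(\kappa v_n)\equiv\kappa_x+T_{v_n}\partial_xv_n .
\]
Moreover,
\[
\|P_{\le c\lambda}\partial_tv_n\|_{L^\infty_tL^2_x}\|\theta_\lambda\|_{L^4_tL^\infty_x}\lesssim\lambda^{\frac32-r_0-r^+}=\lambda^{\frac34-r-\eta},
\]
so $T_{\partial_tv_n}\theta\equiv0$. With \eqref{thetat} we get $\cD T_{v_n}\theta\equiv T_{v_n}\theta_t\equiv T_{v_n}\partial_xv_n$. Thus $\cD\omega\equiv\theta_{xx}$. Commuting $\cD$ with $|D|^{1/2}P_{>1}$ and with $H$ by \eqref{Tbound} proves (iii).

(iv) By \eqref{kin} and \eqref{ThetaH}, $H\partial_xv_\tau-\Theta$ and $H\partial_xv_n+u_x$ belong to $Y^{r-1/4}$. Lemma \ref{l:K} then gives
\[
\cK\zeta^0\equiv H\zeta^0\equiv|D|\kappa-T_{v_\tau}H\partial_xv_\tau-T_{v_n}H\partial_xv_n\equiv|D|\kappa-T_{v_\tau}\Theta+T_{v_n}u_x .
\]
The last two terms cancel the corresponding paraproducts in \eqref{Adef}. Since $T_\Theta v_\tau\equiv T_{u_x}v_n\equiv T_\kappa\kappa\equiv0$,
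\[
A\equiv|D|\kappa+g+\Pi(v_\tau,\Theta)-\Pi(v_n,u_x)-\Pi(\kappa,\kappa).
\]
The constant $g$ is harmless, and the error is covered by Lemma \ref{l:cubic}. The $\Pi$ terms are sums of products $\psi\psi'$ of functions at frequency $\sim\nu$, with $\|\psi\|_{S_\nu}\|\psi'\|_{S_\nu}\lesssim\nu^{1-2r}$. Let $f\in S^r\subset L^2_xL^\infty_t$. For $\nu\gtrsim\lambda$, \eqref{P1} and \eqref{P2} give
\[
\|\psi\cdot\psi'f\|_{N_\lambda}\lesssim\lambda^{s_*-\frac14}\nu^{\frac34-r-r_0}.
\]
For $\nu\ll\lambda$ only the frequencies $\sim\lambda$ of $f$ contribute, and the same estimates give $\nu^{1-2\eta}\lambda^{-1/2-r}$. Both bounds sum to $O(\lambda^{1/2-r-\eta})$.

(v) By \eqref{kin}, \eqref{ThetaH} and \eqref{para},
\[
e_x=-T_{v_\tau}\kappa-HT_{v_n}\kappa+Y^{r-\frac14+\eta}.
\]
Hence $\|e_\lambda\|_2\lesssim\lambda^{-3/4-r}$. Using \eqref{basic} for the paraproducts and Bernstein's inequality for the remainder, we also get $\|e_\lambda\|_{L^\infty_xL^2_t}\lesssim\lambda^{-1/4-r-\eta}$. By \eqref{thetat}, (i) and Lemma \ref{l:K}, the terms $H\kappa_x$ cancel in $e_t$, and $e_t\in Y^{r-1}$. Therefore
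\begin{align*}
\|e_\lambda\|_{L^2_xL^\infty_t}^2&\le\|e_\lambda(0)\|_{L^2}^2+2\|e_\lambda\|_2\|\partial_te_\lambda\|_2\lesssim\lambda^{\frac14-2r},\\
\|e_\lambda\|_{L^4_tL^\infty_x}^2&\lesssim\lambda\|e_\lambda\|_2\|e_\lambda\|_{L^\infty_tL^2_x}\lesssim\lambda^{\frac14-2r}.
\end{align*}
The square sum over unit intervals is bounded by the $L^2_xL^\infty_t$ norm.
\end{proof}

\section{Paralinearization and reduction of the linearized system}\label{s:Reduction}

In this section $(\xi,\zeta)$ is a smooth solution of \eqref{lin} with $\|\xi\|_{S^r}+\|\zeta\|_{S^{r-3/2}}\lesssim1$. For large $\lambda$ we reduce \eqref{lin} to an equation for the operator
\[
L_\lambda=\partial_t+b\partial_x+\tfrac12b_x+i|D|^{\frac32},\qquad b=u_{\le c\lambda}.
\]
From now on, $m$ denotes a dyadic number with $m\sim\lambda^{1/8}$.

\subsection{A Leibniz rule}
\begin{lemma}\label{l:Leibniz}
Let $f,\psi\in S^r$ be smooth, with
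\[
\cD f=f^\bullet+Y^{r-\frac34+\eta},\qquad\cD\psi=\psi^\bullet+Y^{r-\frac34}.
\]
Let $B$ have size $1$ and contain only blocks with $\nu\gtrsim\lambda^{1/8}$. Then $B(f,\psi)\in S^{r-\epsilon}\cap Y^{r+1/4}$, and
\[
\cD B(f,\psi)=B(f^\bullet,\psi)+B(f,\psi^\bullet)+N^{r-\frac12+\delta}.
\]
If the output frequencies of $B$ are comparable to a single large $\lambda$, then $\cD$ may be replaced on the left by $\partial_t+b\partial_x+\frac12b_x$.
\end{lemma}

\begin{proof}
The first claim is proved like \eqref{prod}. Let $B_\lambda$ be the sum of the terms with output frequency $\lambda$, and let $D_m=\partial_t+u_{\le m}\partial_x$. Since $\|B_\lambda\|_2\lesssim\lambda^{-1/4-r}$, \eqref{P2} gives
\[
\|(\cD-D_m)B_\lambda\|_{N_\lambda}+\|(b-u_{\le m})\partial_xB_\lambda\|_{N_\lambda}+\|b_xB_\lambda\|_{N_\lambda}\lesssim m^{-\eta}\lambda^{\frac12-r}.
\]
(For bounded $\lambda$ one simply uses that $u_1$ is bounded.) So it suffices to apply $D_m$, which is a derivation, to the terms \eqref{sep}. All bounds below grow at most polynomially in the translation parameters.

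The commutator $[D_m,P'_\lambda]$ has norm $O(\|\partial_xu_{\le m}\|_{L^\infty})=O(m^2)$ on $L^2$. By \eqref{P1} its total contribution is $O(m^2\lambda^{-1/4-r})=O(\lambda^{-r})$. It remains to estimate $F^\nu P'_\mu\psi$ and $G^\mu P'_\nu f$ in $N_\lambda$, where
\[
F^\nu=D_mP'_\nu f-P'_\nu f^\bullet,\qquad G^\mu=D_mP'_\mu\psi-P'_\mu\psi^\bullet .
\]
We have
\[
F^\nu=P'_\nu(\cD f-f^\bullet)+(u_{\le c\nu}\partial_xP'_\nu-P'_\nu T_u\partial_x)f+(u_{\le m}-u_{\le c\nu})\partial_xP'_\nu f .
\]
If $c\nu\ge m$, then \eqref{Tbound} and \eqref{P1} give $\|F^\nu\|_2\lesssim m^{-\eta}\nu^{3/4-r}$. In the same way $\|G^\mu\|_2\lesssim\mu^{3/4-r}$ if $c\mu\ge m$. These terms fall under cases (1) and (2) of Lemma \ref{l:cubic}, respectively. If $c\nu<m$, then $\|F^\nu\|_2\lesssim m$ and $\mu\sim\lambda$. By \eqref{P2}, such terms sum to $O(m\lambda^{s_*-1/4-r}\log 2m)=O(\lambda^{3/8-r})$. The terms $G^\mu$ with $c\mu<m$ are treated identically.
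\end{proof}

\subsection{Symmetrization}
Some quadratic terms of \eqref{lin} are too large when a high frequency of the coefficients meets a low frequency of $\xi$, or produces a low frequency output. They cancel after the change of unknown
\[
\tilde\zeta=\zeta+\partial_xC(H\omega,\xi),\qquad w=P_{>1}\big(\xi+i|D|^{-\frac32}H\tilde\zeta\big).
\]
As in \eqref{prod},
\begin{equation}\label{zetadiff}
\|\tilde\zeta-\zeta\|_{S^{r-1-\epsilon}\cap Y^{r-3/4}}\lesssim\|\xi\|_{S^r},
\end{equation}
so $w\in S^r$. We write $f^+=f$ and $f^-=\bar f$. Expressions with the signs $\pm$ are summed over all choices of sign.

\begin{proposition}\label{p:sym}
There are bilinear expressions $\cQ$ of size $\min(\lambda,\nu,\mu)$ such that
\begin{equation}\label{weq}
(\cD+i|D|^{\frac32})w=-\tfrac\gamma2H(w-\bar w)+\sT(u_x,w^\pm)+\cQ(U^\pm,w^\pm)+N^{r+\delta}.
\end{equation}
In particular $(\cD+i|D|^{3/2})w\in Y^{r-3/4}$. Moreover, for all $\lambda\ge1$,
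\begin{equation}\label{crude}
\|\partial_t\xi_\lambda\|_2+\|\partial_t\tilde\zeta_\lambda\|_2\lesssim\lambda^3 .
\end{equation}
\end{proposition}

\begin{proof}
The system \eqref{lin} reads
\begin{align*}
\cD\xi&=-T_{u_x}\xi+\cK\zeta-\partial_xC(u,\xi),\\
\cD\zeta&=-T_{u_x}\zeta+\partial_x\big(\xi_{xx}-C(u,\zeta)-A\xi\big)-\gamma\cK\zeta .
\end{align*}
By \eqref{para} and Lemma \ref{l:K}, $\cD\xi=H\zeta+Y^{r-3/4}$. This gives \eqref{crude} for $\xi$. With Lemmas \ref{l:Leibniz} and \ref{l:coef}(iii), it also gives
\[
\cD C(H\omega,\xi)=C(|D|\kappa,\xi)+C(H\omega,H\zeta)+N^{r-\frac12+\delta}.
\]

We now replace the coefficients by their linear parts. By Lemma \ref{l:coef}(iv), $A\xi$ may be replaced by $T_{|D|\kappa}\xi+C(|D|\kappa,\xi)$. The blocks of $C$ have $\nu\gtrsim\lambda,\mu$, and $|D|^{3/2}u^\sharp_{>1}\in Y^{r-3/4+\eta}$. So Lemma \ref{l:cubic} shows that
\[
\partial_xC(u^\sharp,\xi)\in N^{r+\delta},\qquad C(u^\sharp,\zeta)\in N^{r-\frac12+\delta}.
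\]
By \eqref{ell} and Lemma \ref{l:K}, $\ell+H\theta_{>1}\in Y^{r+5/4+\eta}$. The blocks of $\cK_1$ also have $\nu\gtrsim\lambda,\mu$. Lemmas \ref{l:cubic} and \ref{l:K} therefore give, for the frequencies $\lambda\ge2$,
\[
\cK\zeta=H\zeta-\cK_1[H\theta_{>1}]\zeta_{>1}+N^{r+\delta}.
\]
The two terms $C(|D|\kappa,\xi)$ cancel in the equation for $\tilde\zeta$. We arrive at
\begin{align*}
\cD\xi&=H\tilde\zeta-T_{u_x}\xi-q_1-\cK_1[H\theta_{>1}]\zeta_{>1}+N^{r+\delta}\qquad(\lambda\geq2),\\
\cD\tilde\zeta&=\xi_{xxx}-\gamma H\tilde\zeta-T_{u_x}\tilde\zeta-\partial_x\big(q_2+T_{|D|\kappa}\xi\big)+N^{r-\frac32+\delta},
\end{align*}
where
\[
q_1=\partial_xC(\omega,\xi)+|D|C(H\omega,\xi),\qquad q_2=C(\omega,\zeta)-C(H\omega,H\zeta).
\]
The symbol of $q_1$ contains the factor $ik-i|k|\operatorname{sgn}k_1$, and that of $q_2$ contains $1+\operatorname{sgn}k_1\operatorname{sgn}k_2$. Hence $q_1$ has only blocks with $\nu\sim\mu\gtrsim\lambda$, and $q_2$ has only blocks with $\nu\sim\lambda\gtrsim\mu$. The latter fact, with \eqref{dual}, gives \eqref{crude} for $\tilde\zeta$.

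Now form the equation for $w$. The commutators with $\cD$ are of type $\sT(u_x,w^\pm)$, up to terms of bounded frequency. The contributions of $\zeta_1$ to $|D|^{-1/2}q_2$, and of $\kappa_1$ to $|D|^{-1/2}T_{|D|\kappa}\xi$, are in $Y^{r+1/2}$. Regard the remaining terms as acting on $\omega$ or $|D|^{1/2}\theta_{>1}$, and on $\xi$ or $|D|^{-3/2}\zeta_{>1}$. Their blocks and sizes are
\[
\begin{array}{c|c|c}
\text{term}&\text{blocks}&\text{size}\\ \hline
q_1&\nu\sim\mu\gtrsim\lambda&\lambda\\
|D|^{-1/2}T_{|D|\kappa}\xi&\nu\lesssim\mu\sim\lambda&\lambda^{-1/2}\nu^{3/2}\\
|D|^{-1/2}q_2&\nu\sim\lambda\gtrsim\mu&\lambda^{-1/2}\mu^{3/2}\\
\cK_1[H\theta_{>1}]\zeta_{>1}&\nu\gtrsim\lambda,\mu&\lambda\nu^{-3/2}\mu^{3/2}
\end{array}
\]
and each size is $O(\min(\lambda,\nu,\mu))$. In the last two rows the size is also $O(\lambda^{-1/2}\mu^{3/2})$, and $\nu\gtrsim\lambda$. By \eqref{zetadiff} and case (2) of Lemma \ref{l:cubic}, we may replace $\zeta$ there by $\tilde\zeta$, with an error in $N^{r+\delta}$. This proves \eqref{weq}. Its right side is in $Y^{r-3/4}$ by \eqref{P1}, \eqref{Tbound} and \eqref{dual}.
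\end{proof}

\subsection{The normal form}
\begin{proposition}\label{p:NF}
For large $\lambda$ there is a smooth function $\tilde w^\lambda$, with spectrum in $\lambda/4\le|k|\le4\lambda$, such that
\[
\|\tilde w^\lambda-w_\lambda\|_{S_\lambda}\lesssim\lambda^{-r-s_*},\qquad\|(L_\lambda+\tfrac\gamma2H)\tilde w^\lambda\|_{N_\lambda}\lesssim\lambda^{-r-\delta}.
\]
\end{proposition}

\begin{proof}
Apply $P_\lambda$ to \eqref{weq}. Replacing the left side by $L_\lambda w_\lambda$ adds a term $\sT(u_x,w)$. All terms have spectrum in $\lambda/4\le|k|\le4\lambda$. By \eqref{P1}, the blocks of $\sT$ and $\cQ$ with $\min(\nu,\mu)\le m$ contribute $O(m\lambda^{-1/4-r})$ in $L^2$. In the other blocks of $\sT$, Lemma \ref{l:coef}(ii) lets us replace $u$ by $\omega$, with an error $O(m^{-2\eta}\lambda^{-r})$ in $L^2$. Thus
\[
(L_\lambda+\tfrac\gamma2H)w_\lambda=\tfrac\gamma2H\bar w_\lambda+\sum_{\iota_1,\iota_2=\pm}\cQ_{\iota_1\iota_2}(U^{\iota_1},w^{\iota_2})+O_{N_\lambda}(\lambda^{-r-\delta}),
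\]
where $\cQ_{\iota_1\iota_2}$ has size $\min(\lambda,\nu,\mu)$ and only blocks with $\nu,\mu>m$.

Let $\Omega=|k|^{3/2}-\iota_1|k_1|^{3/2}-\iota_2|k_2|^{3/2}$. The numbers $|k|,|k_1|,|k_2|$ are, in some order, $a+a'$, $a$ and $a'$ with $a\ge a'$. Hence
\[
|\Omega|\ge(a+a')^{\frac32}-a^{\frac32}-a'^{\frac32}\ge\tfrac12a^{\frac12}a' .
\]
The derivatives $(a\partial_a)^i(a'\partial_{a'})^j\Omega$ are $O(|\Omega|)$. Let $B_{\iota_1\iota_2}$ have the symbol of $\cQ_{\iota_1\iota_2}$ multiplied by $i/\Omega$. It therefore has size $\lambda^{-1/2}$. Lemma \ref{l:Leibniz} applies to $\lambda^{1/2}B_{\iota_1\iota_2}$, by Lemma \ref{l:coef}(iii) and Proposition \ref{p:sym}. It shows that $B_{\iota_1\iota_2}(U^{\iota_1},w^{\iota_2})$ is $O(\lambda^{-r-s_*})$ in $S_\lambda$, and that
\[
L_\lambda B_{\iota_1\iota_2}(U^{\iota_1},w^{\iota_2})=-\cQ_{\iota_1\iota_2}(U^{\iota_1},w^{\iota_2})+O_{N_\lambda}(\lambda^{-r-\delta}).
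\]
Finally, $\|(\partial_t-i|D|^{3/2})\bar w_\lambda\|_2\lesssim\lambda^{1+\epsilon-r}$. So $B_0=\frac{i\gamma}4|D|^{-3/2}H\bar w_\lambda$ satisfies $\|L_\lambda B_0+\frac\gamma2H\bar w_\lambda\|_2\lesssim\lambda^{-r-s_*}$. We take $\tilde w^\lambda=w_\lambda+B_0+\sum B_{\iota_1\iota_2}(U^{\iota_1},w^{\iota_2})$.
\end{proof}

On these functions $L_\lambda$ commutes with $H$ and with the projections onto positive and negative frequencies. The term $\frac\gamma2H$ can therefore be removed by the factor $e^{\gamma tH/2}$.

\section{Energy estimate and the dispersive estimates}\label{s:Disp}

The aim of this section is the following estimate.

\begin{proposition}\label{p:disp}
Let $\lambda$ be large, and let $w$ be smooth with spectrum in $\lambda/4\le|k|\le4\lambda$. Then
\[
\|w\|_{S_\lambda}\lesssim\|w(0)\|_{L^2}+\|L_\lambda w\|_{N_\lambda}.
\]
\end{proposition}

\subsection{Energy, local smoothing and bilinear estimates}
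Here only the size of $b$ matters. A \emph{wave of frequency} $\lambda$ is a smooth function $w$ with spectrum in $[\lambda/4,4\lambda]$ or in $[-4\lambda,-\lambda/4]$, together with a smooth real function $b=O(\lambda^\epsilon)$. It moves to the right in the first case and to the left in the second. Frequencies of waves are assumed large. Let $a(k)$ be $|k|^{3/2}$, cut off smoothly outside $\lambda/8\le|k|\le8\lambda$, and set
\[
L=\partial_t+b\partial_x+\tfrac12b_x+ia(D),\qquad E(w)^2=\|w(0)\|_{L^2}^2+\|\bar w\,Lw\|_{L^1_{t,x}}.
\]
A translate in $x$ of a wave is a wave with the same $E$.

For $\lambda^{-1}\lesssim d\lesssim\lambda^{1/2}$, we divide $\R$ into intervals $I$ of length $d$ with centers $x_I$. Put $\chi_I=\chi((x-x_I)/d)$, where $\chi$ is a real Schwartz function with compact spectrum and $\chi\ge1$ on $[-1,1]$.

\begin{lemma}\label{l:Morawetz}
Let $w$ and $\psi$ be waves of frequencies $\lambda$ and $\nu$.
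\begin{enumerate}
\item[(a)] $\|w\|_{L^\infty_tL^2_x}+\lambda^{1/4}\|w\|_{L^\infty_xL^2_t}\lesssim E(w)$.
\item[(b)] If $\nu\le c\lambda$, or if $\nu\sim\lambda$ and the waves move in opposite directions, then $\|w\psi\|_2\lesssim\lambda^{-1/4}E(w)E(\psi)$.
\item[(c)] $\|\chi_Iw\|_{L^\infty_tL^2_x}\lesssim E(\chi_Iw)\lesssim E(w)$, and $\sum_IE(\chi_Iw)^2\lesssim\lambda^{1/2}d^{-1}E(w)^2$.
\item[(d)] If $\nu\sim\lambda$ and the waves move in opposite directions, then
\[
\sum_I\|w\psi\|_{L^\infty_tL^1_x(I)}\lesssim(\lambda^{1/2}/d)^{1/2}E(w)E(\psi).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The $L^\infty_tL^2_x$ bounds hold because $L-\partial_t$ is skew-adjoint. We may suppose that $w$ moves to the right. Then
\[
\partial_t|w|^2+\partial_xj_w=2\Re(\bar wLw),
\]
where $j_w-b|w|^2$ is the Hermitian form in $w$ with symbol $(k^{3/2}-k'^{3/2})/(k-k')$. The difference between this symbol and $\frac32(kk')^{1/4}$ is symmetric and vanishes on the diagonal. So it is divisible by $(k-k')^2$, and
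\begin{equation}\label{flux}
j_w=\tfrac32\big||D|^{\frac14}w\big|^2+\partial_x^2p_w+b|w|^2,\qquad\lambda^2|p_w|+|j_w|\le C\lambda^{\frac12}\sM_\lambda|w|^2,
\end{equation}
with $C$ absolute. For a wave moving to the left, the first term changes sign.

We prove (b), allowing as a third case a time-independent $\psi\in L^2$, with $j_\psi=0$ and $E(\psi)=\|\psi\|_{L^2}$. Let $\mathcal I=\sup_y\|w\,\psi(\cdot-y)\|_2^2$, and let $N$ be a large constant. Let $\varrho$ increase from $0$ to $1$, with $\varrho'$ a standard bump of width $N/\lambda$ and arbitrary center. Differentiating $\iint\varrho(x-x')|w(x)|^2|\psi(x')|^2dx\,dx'$ in time, we find
\[
\Big|\iiint\varrho'(x-x')\big(j_w(x)|\psi(x')|^2-|w(x)|^2j_\psi(x')\big)\,dx\,dx'dt\Big|\le CE(w)^2E(\psi)^2 .
\]
After two integrations by parts, the last two terms of $j_w$ contribute at most $(CN^{-2}\lambda^{1/2}+\|b\|_{L^\infty})\mathcal I$. If $\nu\le c\lambda$, then $j_\psi$ contributes at most $Cc^{1/2}\lambda^{1/2}\mathcal I$. In the opposite direction case, the first term of $j_\psi$ has the favorable sign, and its other terms are treated like those of $j_w$.

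On the other hand, $|w|^2\le C\lambda^{-1/2}\sM_\lambda||D|^{1/4}w|^2$, and the kernel of $\sM_\lambda$ is at most $CN$ times an average of translates of $\varrho'$. In the first case we conclude that
\[
\lambda^{\frac12}\mathcal I\le CN\Big(E(w)^2E(\psi)^2+\big(N^{-2}\lambda^{\frac12}+\|b\|_{L^\infty}+c^{\frac12}\lambda^{\frac12}\big)\mathcal I\Big).
\]
Choose $N$ large, then $c$ small, and then $\lambda$ large, and absorb the last terms. The other two cases are the same, without the term containing $c$. This proves (b). In the third case, letting $|\psi|^2$ tend to a point mass proves (a). The argument permits a bounded enlargement of the spectra, so (a) and (b) apply to $\chi_Iw$ and $\chi_I\psi$ when $d\ge1$.

Let $\varpi_I=\langle(x-x_I)/d\rangle^{-2}$. The kernel of $a(D)$ gives $\|[L,\chi_I]w\|_{L^2_x}\lesssim\lambda^{1/2}d^{-1}\|\varpi_Iw\|_{L^2_x}$. Thus at each time
\begin{equation}\label{locmass}
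\int|\chi_Iw|\,|L(\chi_Iw)|\,dx\lesssim\int\chi_I^2|\bar wLw|\,dx+\lambda^{\frac12}d^{-1}\|\varpi_Iw\|_{L^2_x}^2 .
\end{equation}
Integrate in time. For a single $I$ use (a), and otherwise sum over $I$. This proves (c).

The left side of \eqref{locmass} controls the derivative of $\|\chi_Iw\|_{L^2_x}^2$. By (b) for the translates of $\psi$,
\[
\sum_I\int\|\varpi_Iw\|_{L^2_x}^2\|\varpi_I\psi\|_{L^2_x}^2\,dt\lesssim d\,\mathcal I\lesssim d\lambda^{-\frac12}E(w)^2E(\psi)^2 .
\]
The product rule then gives $\sum_I\sup_t\|\chi_Iw\|_{L^2_x}^2\|\chi_I\psi\|_{L^2_x}^2\lesssim E(w)^2E(\psi)^2$. Apply this to $\chi_{I^*}w$ and $\chi_{I^*}\psi$, where $I^*$ runs over the intervals of length $\lambda^{1/2}$. By the Cauchy-Schwarz inequality, the intervals $I$ that meet $I^*$ contribute $O((\lambda^{1/2}/d)^{1/2}E(\chi_{I^*}w)E(\chi_{I^*}\psi))$ to the sum in (d). Summing over $I^*$ with (c) finishes the proof.
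\end{proof}

\subsection{Structure of the advection velocity}
In the rest of this section $\lambda$ is large, $m\sim\lambda^{1/8}$, and
\[
d=\lambda^{4\epsilon}=\lambda^{\frac1{50}},\qquad K=\lambda^{\frac12}/d=\lambda^{\frac{12}{25}}.
\]
By \eqref{kin}, $u$ is made of $v_\tau$ and a primitive of $\kappa v_n$. The next lemma treats these two parts.

\begin{lemma}\label{l:adv}
\begin{enumerate}
\item[(a)] If $w$ is a wave of frequency $\lambda$ and $\nu\le c\lambda$, then
\[
\|wP_\nu v_\tau\|_2+\nu^{-\frac12}\|w\kappa_\nu\|_2\lesssim\lambda^{-\frac14}\nu^{-\frac13}E(w).
\]
\item[(b)] The function $q=\kappa v_n-\kappa_{\le m}P_{\le m}v_n$ satisfies
\[
\|q\|_*:=\inf_{q=q'+\partial_xq''}\big(d\|q'\|_{L^1_xL^\infty_t}+\|q''\|_{L^1_xL^\infty_t}\big)\lesssim d^{-1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Proposition \ref{p:NF} to the solution $(v_n,\zeta^0)$ at a large frequency $\nu$. The positive and negative frequency parts of $\tilde w^\nu$ are waves $\psi^{\nu,\pm}$. Their $S_\nu$ norms are $O(\nu^{-r})$, and by \eqref{dual} so is $E(\psi^{\nu,\pm})$. By Lemma \ref{l:coef}(i) and \eqref{zetadiff},
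\[
P_\nu v_n+i|D|^{-\frac12}\kappa_\nu=\psi^{\nu,+}+\psi^{\nu,-}+O_{S_\nu}(\nu^{-r-s_*}).
\]
Put $f^{\nu,\pm}=\Re\psi^{\nu,\pm}$ and $\Lambda=|D|^{1/2}H$. Since $\Im\psi^{\nu,\pm}=\pm Hf^{\nu,\pm}$, we have
\begin{equation}\label{waves}
P_\nu v_n=f^{\nu,+}+f^{\nu,-}+O(\nu^{-r}),\qquad\kappa_\nu=\Lambda f^{\nu,+}-\Lambda f^{\nu,-}+O(\nu^{\frac12-r}),
\end{equation}
with errors measured in $L^2_xL^\infty_t$. By Lemma \ref{l:coef}(v), $P_\nu v_\tau=-HP_\nu v_n+O(\nu^{1/8-r})$ in the same norm, and $\frac18-r<-\frac13$. Part (a) follows from Lemma \ref{l:Morawetz}(b) for the waves and their translates, and from Lemma \ref{l:Morawetz}(a) for the errors and for bounded $\nu$.

For (b), write $q$ as the sum of $\kappa_\nu P_{\nu'}v_n$ over $\max(\nu,\nu')>m$. If $\nu$ and $\nu'$ are not comparable, the product has frequency $\sim\max(\nu,\nu')$. By \eqref{basic}, its norm $\|\cdot\|_*$ is $O(\max(\nu,\nu')^{-1/2}\min(\nu,\nu')^{-\eta})$. These terms sum to $O(m^{-1/2})=O(d^{-1})$.

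If $\nu\sim\nu'$, insert \eqref{waves} and symmetrize in $\nu,\nu'$. Two waves moving in the same direction give
\[
\pm\big(\Lambda f^{\nu,\pm}\cdot f^{\nu',\pm}+f^{\nu,\pm}\cdot\Lambda f^{\nu',\pm}\big).
\]
The symbol of $\Lambda$ is odd, so the symbol of this expression vanishes when $k_1+k_2=0$. It is therefore the derivative of a bilinear operator whose kernel has $L^1$ norm $O(\nu^{-1/2})$. These terms again sum to $O(m^{-1/2})$.

Let $F$ be one of the remaining products. It contains either two waves moving in opposite directions or an error from \eqref{waves}. For $\rho\in d^{-1}\{1,2,4,\dots\}$ with $\rho\lesssim\nu$, we have
\[
\sum_{|I|=1/\rho}\|F\|_{L^\infty_tL^1_x(I)}\lesssim\nu^{\frac12-2r}(\rho\nu^{\frac12})^{\frac12}.
\]
In the first case this is Lemma \ref{l:Morawetz}(d). In the second it follows from Lemma \ref{l:Morawetz}(c) and the Cauchy-Schwarz inequality. Both apply because $d\le\nu^{1/2}$. The left side bounds the $L^1_xL^\infty_t$ norm of the convolution of $F$ with a Schwartz kernel at scale $1/\rho$. Put the frequencies $|k|\lesssim1/d$ of $F$ into $q'$, and decompose the others dyadically and put them into $\partial_xq''$. This gives
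\[
\|F\|_*\lesssim\sum_\rho\rho^{-\frac12}\nu^{\frac34-2r}\lesssim d^{\frac12}\nu^{-\frac6{25}}.
\]
The sum over $\nu\gtrsim m$ is $O(\lambda^{\frac1{100}-\frac3{100}})=O(d^{-1})$.
\end{proof}

\subsection{The Strichartz and maximal function estimates}
\begin{proof}[Proof of Proposition \ref{p:disp}]
We may assume that $w$ is a wave, with $b=u_{\le c\lambda}$. Put $f=Lw=L_\lambda w$. By \eqref{dual}, $E(w)^2\le\|w(0)\|_{L^2}^2+\|w\|_{S_\lambda}\|f\|_{N_\lambda}$. So it suffices to prove $\|w\|_{S_\lambda}\lesssim1$ under the normalization $E(w)+\|f\|_{N_\lambda}=1$. Lemma \ref{l:Morawetz}(a), and (c) with unit intervals, bound three of the five norms. It remains to bound those in $L^4_tL^\infty_x$ and $L^2_xL^\infty_t$.

Let $I$ run over the intervals of length $d$, and put
\[
E_I=\sum_{\tilde I}\langle(x_I-x_{\tilde I})/d\rangle^{-2}\big(E(\chi_{\tilde I}w)+\|1_{\tilde I}f\|_{N_\lambda}\big).
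\]
All Lebesgue exponents in $N_\lambda$ are at most $2$. With Lemma \ref{l:Morawetz}(c), this gives
\begin{equation}\label{EI}
E_I\lesssim1,\qquad\sum_IE_I^2\lesssim K .
\end{equation}

\emph{Step 1: a phase on each interval.} Let $\tilde\chi_I$ be a standard cutoff, equal to $1$ on $3I$ and supported in $5I$. Define $\Psi=\Psi^{\rm hi}+\Psi^{\rm lo}_I$ by
\begin{align*}
\Psi^{\rm hi}&=-\tfrac23\partial_x^{-1}\sum_{1<\nu\le c\lambda}P_\nu v_\tau,\\
\Psi_I^{\rm lo}&=-\tfrac23\tilde\chi_I\int_{x_I}^x\Big(P_1v_\tau-\int_{x_I}^{x'}\kappa_{\le m}P_{\le m}v_n\,dx''\Big)dx'.
\end{align*}
The inner integral is bounded, as in Lemma \ref{l:coef}(i). So on $3I$ the function $b+\frac32\Psi_x$ is bounded, and by \eqref{kin} its derivative is $-P_{\le c\lambda}q$. Write it as $c_I(t)+\rho_I(t,x)$, where $c_I$ is its mean over $3I$. Lemma \ref{l:adv}(b) gives
\begin{equation}\label{rho}
\lambda\sum_I\|\rho_I\|_{L^1_x(3I)L^\infty_t}+\|P_{\le c\lambda}q\|_{L^1_xL^\infty_t}\lesssim\lambda/d .
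\end{equation}

Next we bound the derivatives of $\Psi$. By Lemma \ref{l:coef}(i), $\Psi_t^{\rm hi}$ equals $-\frac23\sum_{1<\nu\le c\lambda}\kappa_\nu$ up to $O(\lambda^\epsilon)$ in $L^2_xL^\infty_t$. Lemma \ref{l:adv}(a), applied to the translates of $w$, therefore gives
\begin{equation}\label{hi}
\Big\|\Big(\lambda^{\frac12}|\Psi_t^{\rm hi}|+(1+\sM_\lambda)\big(\lambda^{\frac12+\epsilon}|\Psi_x^{\rm hi}|+|\Psi_{xx}^{\rm hi}|\big)\Big)w\Big\|_2\lesssim\lambda^{\frac5{12}}\le K .
\end{equation}
For the low part, Lemma \ref{l:coef}(i) gives at each time
\begin{align*}
\|\partial_t\Psi_I^{\rm lo}\|_{L^\infty_x}&\lesssim d\big(\|\partial_tP_1v_\tau\|_{L^2(5I)}+m^{2-r_0}\|P_{\le m}v_n\|_{L^2(5I)}+m^{\frac32-r_0}\|\kappa_{\le m}\|_{L^2(5I)}\big),\\
\|\partial_x\Psi_I^{\rm lo}\|_{L^\infty_x}&\lesssim\|P_1v_\tau\|_{H^1(5I)}+m^\epsilon\|P_{\le m}v_n\|_{L^2(5I)},
\end{align*}
and $\|\partial_x^2\Psi_I^{\rm lo}\|_{L^\infty}\lesssim m$. After taking the supremum in time, the two right sides have $\ell^2$ norms in $I$ of order $dm^{2-r_0}$ and $m^\epsilon$. Also $\|1_{3I}w\|_2\lesssim d^{1/2}\lambda^{-1/4}$. So the expression in \eqref{hi}, formed with $\Psi_I^{\rm lo}$ and restricted to $3I$, has $\ell^2$ norm in $I$ at most
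\begin{equation}\label{lo}
C\lambda^{\frac14}d^{\frac32}m^{2-r_0}\lesssim\lambda^{0.47}\le K .
\end{equation}
Finally, these bounds and Bernstein's inequality give
\begin{equation}\label{Psi}
|c_I|\lesssim1,\qquad|\Psi_x|+\lambda^{-\frac12}|\Psi_t|+\lambda^{-1}|\Psi_{xx}|\lesssim\lambda^\epsilon .
\end{equation}

Define
\[
\Phi(t,x,k)=\Big(x-\int_0^tc_I\Big)k-t|k|^{\frac32}+|k|^{\frac12}\Psi(t,x),\qquad\lambda/8\le|k|\le8\lambda .
\]
If $\check a$ is the kernel of $a(D)$, then
\[
e^{-i\Phi}a(D)e^{i\Phi}=\int\check a(y)e^{-iky}e^{i|k|^{1/2}(\Psi(x-y)-\Psi(x))}\,dy .
\]
Expand the last exponential to first order in $y$. The result is $|k|^{3/2}+\frac32k\Psi_x$, with an error $O(\sM_\lambda(\lambda^{1/2}\Psi_x^2+|\Psi_{xx}|))$. The same bound holds for the $\lambda\partial_k$ derivatives of the error. In $\mathfrak r=e^{-i\Phi}Le^{i\Phi}$, the terms of order one thus add up to $ik(b-c_I+\frac32\Psi_x)=ik\rho_I$. On $3I$ we also have $b_x=-\frac32\Psi_{xx}-P_{\le c\lambda}q$. Hence $|(\lambda\partial_k)^j\mathfrak r|\lesssim_j\mathfrak e_I$ on $3I$, where
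\[
\mathfrak e_I=\lambda|\rho_I|+|P_{\le c\lambda}q|+\lambda^{\frac12}|\Psi_t|+(1+\sM_\lambda)\big(\lambda^{\frac12+\epsilon}|\Psi_x|+|\Psi_{xx}|\big)\lesssim\lambda^{1+\epsilon}.
\]
For $I'\subset3I$ put $\mathsf s(I')=\lambda^{-1/4}\|\mathfrak e_Iw\|_{L^1_x(I')L^2_t}$, and let $\mathsf s_I=\mathsf s(3I)$. By \eqref{rho} and local smoothing, the first two terms of $\mathfrak e_I$ contribute to $(\mathsf s_I)$ a sequence with sum $O(K)$. By \eqref{hi} and \eqref{lo}, the others contribute a sequence whose squares have sum $O(\lambda^{-1/2}dK^2)=O(K)$. Therefore
\begin{equation}\label{sI}
\sum_I\min(\mathsf s_I,\mathsf s_I^2)\lesssim K .
\end{equation}

\emph{Step 2: the parametrix.} Let $p$ be a smooth real cutoff, equal to $1$ for $\frac14\le|k|\le4$ and supported in $\frac18<|k|<8$. For $G\in L^2_k$ set
\[
\cE(t)G=\int e^{i\Phi}p(k/\lambda)G(k)\,dk,\qquad\|F\|_{\rm Str}=\lambda^{-\frac18}\|F\|_{L^4_tL^\infty_x}+\lambda^{-\frac14}\|F\|_{L^4_xL^\infty_t}.
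\]
Let $\Delta=|x-x'|+\lambda^{1/2}|t-t'|$. By \eqref{Psi}, the phase in the kernel of $\cE(t)\cE(t')^*$ differs from $(x-x')k-(t-t')|k|^{3/2}$ by $O(\lambda^{\epsilon-1/2}\cdot\lambda\Delta)$, and so do its $\lambda\partial_k$ derivatives. So its first or second derivative in $k/\lambda$ has size $\lambda\Delta$. By van der Corput's lemma the kernel is
\[
O(\lambda\langle\lambda\Delta\rangle^{-\frac12})=O\big(\min(\lambda^{\frac14}|t-t'|^{-\frac12},\lambda^{\frac12}|x-x'|^{-\frac12})\big).
\]
When $t=t'$ or $x=x'$ the phase is nonstationary, and the kernel is $O(\lambda\langle\lambda\Delta\rangle^{-10})$. The $TT^*$ argument, with the Hardy-Littlewood-Sobolev inequality and Schur's test, gives
\[
\|\cE G\|_{\rm Str}+\|\cE G\|_{L^\infty_tL^2_x}+\lambda^{\frac14}\|\cE G\|_{L^\infty_xL^2_t}\lesssim\|G\|_{L^2}.
\]
Since $s_*-\frac14\ge\frac18$, duality shows that $F\mapsto\int\cE(t')^*F\,dt'$ is bounded from $N_\lambda$ to $L^2_k$. The argument of Christ-Kiselev \cite{CK} then yields
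\begin{equation}\label{CK}
\Big\|\cE(t)\int_0^t\cE(t')^*F(t')\,dt'\Big\|_{\rm Str}\lesssim\|F\|_{N_\lambda}.
\end{equation}
Indeed, the square of each of the three norms in $N_\lambda$ is superadditive over time intervals, and the fourth power of each norm in ${\rm Str}$ is subadditive. So the $j$th generation of the Whitney decomposition of $\{t'<t\}$ adapted to $F$ contributes $O(2^{j/4-j/2})$. The same proof allows $L^1_xL^2_t$ to contain point masses in $x$, and allows a bounded function of $k$ between $\cE$ and $\cE^*$.

\emph{Step 3: subdivision in space.} Divide $I$ into at most $1+\mathsf s_I$ intervals $I'$ with $\mathsf s(I')\le1$. Let $I''$ be the $\lambda^{-3/4}$ neighborhood of $I'$. Since $\mathfrak e_I\lesssim\lambda^{1+\epsilon}$, local smoothing gives $\mathsf s(I'')\lesssim\min(1,\mathsf s_I)$. Put $G_{I'}(t)=\cE(t)^*(1_{I''}w)$. Then $\|G_{I'}(0)\|_{L^2}\lesssim E_I$, and
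\[
\partial_tG_{I'}=\cE(t)^*\big(1_{I''}f+bw\,\partial_x1_{I''}+i[a(D),1_{I''}]w\big)+p(k/\lambda)\int_{I''}e^{-i\Phi}\bar{\mathfrak r}\,w\,dx .
\]
The two commutator terms have $L^1_xL^2_t$ norm at most $C\lambda^{1/2}$ times the values of $(1+\sM_\lambda)\|w\|_{L^2_t}$ at the endpoints of $I''$. By Lemma \ref{l:Morawetz}(a) for the functions $\chi_{\tilde I}w$, this is $O(\lambda^{1/4}E_I)$. In the last term, expand $\mathfrak r$ in a Fourier series in $k/\lambda$ on the support of $p$. The $j$th coefficient is $O(\langle j\rangle^{-2}\mathfrak e_I)$. Thus \eqref{CK} gives
\[
\|\cE G_{I'}\|_{\rm Str}\lesssim E_I+\min(1,\mathsf s_I).
\]
Let $Z_I^4=\sum_{I'\subset I}\|\cE G_{I'}\|_{\rm Str}^4$. If $\mathsf s_I\le1$ then $Z_I\lesssim E_I+\mathsf s_I\lesssim1$. If $\mathsf s_I>1$ then $Z_I^4\lesssim\mathsf s_I$. By \eqref{EI} and \eqref{sI},
\[
\sum_I(Z_I^2+Z_I^4)\lesssim K .
\]
So the function $w^*=\sum_I\sum_{I'\subset I}1_{I'}|\cE G_{I'}|$ satisfies
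\begin{align*}
\|w^*\|_{L^4_tL^\infty_x}^4&\le\lambda^{\frac12}\sum_IZ_I^4\lesssim\lambda^{1-4\epsilon}=\lambda^{4(s_*-\frac14)},\\
\|w^*\|_{L^2_xL^\infty_t}^2&\le d^{\frac12}\lambda^{\frac12}\sum_IZ_I^2\lesssim\lambda^{1-2\epsilon}=\lambda^{2s_*}.
\end{align*}

It remains to compare $w$ with $w^*$. By \eqref{Psi} and integration by parts, the kernel of $\frac1{2\pi}\cE(t)\cE(t)^*-p^2(D/\lambda)$ is at most $C\lambda^{\epsilon-1/2}$ times that of $\sM_\lambda$. On $I'$ we also have $|p^2(D/\lambda)(1_{\R\setminus I''}w)|\lesssim\lambda^{-1/4}\sM_\lambda|w|$. Since $p^2(D/\lambda)w=w$, it follows that
\[
|w|\le w^*+C\lambda^{-\frac14}\sM_\lambda|w| .
\]
For large $\lambda$ the last term is absorbed in both norms.
\end{proof}

\section{The local well-posedness of the Cauchy problem}\label{s:Cauchy}

\subsection{Estimates for the linearized and the full system}\label{s:linest}
We still assume \eqref{boot}.

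\begin{proposition}\label{p:lin}
Let $r\le s\le r+\delta/2$. Every smooth solution of \eqref{lin} satisfies
\[
\|(\xi,\zeta)\|_{S^s\times S^{s-3/2}}\lesssim\|(\xi,\zeta)(0)\|_{H^s\times H^{s-3/2}}+\|(\xi,\zeta)\|_{S^r\times S^{r-3/2}}.
\]
If $T$ is small in terms of $M$, the last term may be omitted.
\end{proposition}

\begin{proof}
Normalize the last term to be $1$. Apply Proposition \ref{p:disp} to $e^{\gamma tH/2}\tilde w^\lambda$, with $\tilde w^\lambda$ from Proposition \ref{p:NF}. For large $\lambda$ we obtain
\begin{equation}\label{high}
\|w_\lambda\|_{S_\lambda}\lesssim\|w_\lambda(0)\|_{L^2}+\lambda^{-r-\delta}.
\end{equation}
Together with \eqref{zetadiff}, this proves the first claim.

For the second, use \eqref{high} when $\lambda>\lambda_0$, and use \eqref{short} and \eqref{crude} when $\lambda\le\lambda_0\le T^{-1/2}$. By \eqref{zetadiff},
\[
1\lesssim\|(\xi,\tilde\zeta)\|_{S^r\times S^{r-3/2}}\lesssim\|(\xi,\tilde\zeta)(0)\|_{H^r\times H^{r-3/2}}+\lambda_0^{-\delta}+T^{\frac12}\lambda_0^{r+3}.
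\]
Choose $\lambda_0$ large and then $T$ small, and absorb the last two terms. Finally, the product estimate at time $0$ gives $\|(\tilde\zeta-\zeta)(0)\|_{H^{r-3/2}}\lesssim\|\xi(0)\|_{H^r}$.
\end{proof}

\begin{proposition}\label{p:gain}
If $r<r'<s\le r+\delta/2$, then
\[
\sup_{0\le t\le T}\cA_s(\X(t))+\cM_{r'}(T)\lesssim\cA_s(\X(0)).
\]
\end{proposition}

\begin{proof}
Apply Proposition \ref{p:lin} to $(v_n,\zeta^0)$. By Lemma \ref{l:coef}(i) and the composition estimates, the right side is $O(\cA_s(\X(0)))$; recall that $\cA_s\ge1$. Since $\zeta^0-\kappa_x\in S^{r-1-\epsilon}$, we get
\[
\|v_n\|_{S^s}+\|\theta\|_{S^{s+1/2}}\lesssim\cA_s(\X(0)).
\]
The holomorphic function $\log(1+\W)$ has imaginary part $\theta\circ h^{-1}$. This bounds $\W$ in $L^\infty_tH^{s+1/2}$. The identities \eqref{vn} bound $Q_\alpha$ and $v_\tau$ in $L^\infty_tH^s$. The latter bound controls the first of the five norms in $\|v_\tau\|_{S^{r'}}$. The other four are controlled by $v_\tau=H(e-v_n)$ and Lemma \ref{l:coef}(v).
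\end{proof}

\subsection{Existence of regular solutions on a uniform interval}
We use the following theory for smooth data, which is contained in \cite[Theorems 1.1 and 1.3, Proposition 5.1]{Wan}. Smooth data have a unique maximal smooth solution. It continues as long as all the quantities $\cA_j$ stay bounded. On a family of solutions for which all $\cA_j$ are uniformly bounded on $[0,T]$, the solution is a Lipschitz function of the data in each $\cX^j$. The $L^2$ norm of $W$ is included by integrating the first equation of \eqref{WW}.

\begin{proof}[Proof of Theorems \ref{t:Energy} and \ref{t:Str}]
Choose $\eta$ so that $r_0<s$. Then choose $r_0\le r<r'<s<s_1=r+\delta/2$. For a smooth solution, $\cM_r(T)$ is continuous in $T$, and $\cM_r(0)$ is bounded in terms of $M_0$.

Suppose that $\cM_r(T)\le M$. By Proposition \ref{p:gain}, $\cM_{r'}(T)\le C(M,M_0)$. So the frequencies above $\lambda_0$ contribute at most $C(M,M_0)\lambda_0^{r-r'}$ to the three $S$ norms in \eqref{boot}. For the lower frequencies we use \eqref{short} and Lemma \ref{l:coef}(i). Moreover, \eqref{WW} bounds $\partial_t\X$ in $L^\infty_t(L^2\times H^{-2})$. By interpolation, $\|\X(t)-\X_0\|_{\cX^r}\le C(M,M_0)T^\vartheta$ for some $0<\vartheta\le\frac12$. Altogether, for $T$ small in terms of $\lambda_0$, $M$ and $M_0$,
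\[
\cM_r(T)\le C_1(M_0)+C(M,M_0)\big(\lambda_0^{r-r'}+T^\vartheta\lambda_0^2\big),
\]
where $C_1\ge\cM_r(0)$ does not depend on $M$. Take $M=C_1+2$, then $\lambda_0$ large, and then $T$ small. The right side is at most $C_1+1$. By continuity, $\cM_r\le M$ up to a time $T=T(M_0)$, as long as the smooth solution exists.

The number $\delta$ does not depend on $r$, and Proposition \ref{p:gain} requires no smallness of $T$. Applying it repeatedly, with $r$ increasing by $\delta/4$ each time, we bound every $\cA_j$ on this interval in terms of the data. The solution therefore exists on $[0,T]$. Proposition \ref{p:gain} with $s'$ in place of $s$ gives Theorem \ref{t:Energy}.

The bound for $\cM_{r'}(T)$, for every $r'<s$, puts $\theta$ in $L^4_tC_*^{r'+1/4+\epsilon}$ and $V$ in $L^4_tC_*^{r'-1/4+\epsilon}$. Returning to $\log(1+\W)$ and $R$ by composition with $h^{-1}$ gives Theorem \ref{t:Str}.
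\end{proof}

\subsection{Contraction estimate}
Fix a point of $\cO^s$. Let $\mathcal U\subset\cO^s$ be an open ball around it on which $\cA_s$ is at most twice its value at that point. Choose $T$ as above, and small enough for the last claim of Proposition \ref{p:lin}.

Join two smooth data in $\mathcal U$ by a segment. The corresponding solutions form a Lipschitz curve in $H^j([0,T]\times\R)$ for each $j$. This curve is differentiable almost everywhere, and at such a point \eqref{linvar} defines a smooth solution of \eqref{lin}. The functions $\dot W/(1+\W)$ and $\dot Q_\alpha-(R\dot W)_\alpha$ are holomorphic, and $\|R\dot W\|_{H^{s-1/2}}\lesssim\|R\|_{H^s}\|\dot W\|_{H^s}$. Hence at each time
\[
\|(\xi,\zeta)\|_{H^s\times H^{s-3/2}}\sim\|\dot\X\|_{\cX^{s-3/2}}.
\]
Proposition \ref{p:lin} and integration along the segment prove \eqref{Lip} for smooth data.

\subsection{Construction of rough solutions}
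We use frequency envelopes as in \cite{ITprimer}. Let $\X_0\in\mathcal U$. For large dyadic $N$, the smooth pair $P_{\le N}\X_0$ lies in $\mathcal U$; let $\X^N$ be its solution. With $\varsigma=s_1-s$, define the square summable sequence
\[
c_N=N^{-\varsigma}+\sum_\lambda\min(\lambda/N,N/\lambda)^\varsigma\|P_\lambda\X_0\|_{\cX^s}.
\]
Theorem \ref{t:Energy} and \eqref{Lip} give
\[
\|\X^N\|_{L^\infty_t\cX^{s_1}}\lesssim N^\varsigma c_N,\qquad\|\X^{2N}-\X^N\|_{L^\infty_t\cX^{s-3/2}}\lesssim N^{-\frac32}c_N .
\]
So $\|P_\lambda(\X^{2N}-\X^N)\|_{L^\infty_t\cX^s}\lesssim\min(\lambda/N,N/\lambda)^\varsigma c_N$. It follows that $\X^N$ converges in $C([0,T];\cX^s)$ to a limit $\X$, and that
\begin{equation}\label{tail}
\|\X-\X^N\|_{L^\infty_t\cX^s}^2\lesssim\sum_{N'\ge N}c_{N'}^2 .
\end{equation}
The bound for $\cA_s$ passes to the limit, so $\X$ takes values in $\cO^s$. Since $s>\frac14$, each nonlinear term in \eqref{WW} is continuous from $\cO^s$ to $H^{-1}$. Thus $\X$ is a solution. The estimate \eqref{Lip} also passes to the limit. For smooth data, $\X$ is the smooth solution.

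\subsection{Continuous dependence on the data}
Let $\X_{0,j}\to\X_0$ in $\mathcal U$. These data form a compact subset of $\cX^s$, so the right side of \eqref{tail} tends to zero as $N\to\infty$, uniformly in $j$. For fixed large $N$, the data $P_{\le N}\X_{0,j}$ converge in every Sobolev space, and their solutions obey uniform bounds of every order. By the theory for smooth data, $\X_j^N\to\X^N$ in $C([0,T];\cX^s)$. Letting first $j$ and then $N$ tend to infinity, we obtain $\X_j\to\X$ in this space. This proves the continuity and uniqueness statements, and completes the proof of Theorem \ref{t:Main}.

Finally, suppose that $\gamma=0$. The norm $\|W\|_{L^2}$ entered the a priori estimates only through the terms $\gamma\Im z$, so it may be left out of $\cA_s$. The construction above used \eqref{Lip} only for the data $P_{\le2N}\X_0$ and $P_{\le N}\X_0$, whose difference has no low frequencies. Existence, continuous dependence and uniqueness therefore hold for $(\W,R)\in\cH^s$, $s>s_*$, without the condition $W\in L^2$.

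\end{document}
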